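\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\AS}{AS}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\mc}[1]{\mathcal{#1}}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{theorem-nonumber}{Theorem}

\begin{document}

\title[Profinite Quotients of Fundamental Groups]{Profinite Quotients of the Fundamental Group of an Affine Curve in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14H30, 14F35, 14G17, 20E18}
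\keywords{\'Etale fundamental group, Abhyankar's conjecture, embedding problem, quasi-$p$ group, Hilbert scheme.}

\begin{abstract}
Let $U$ be a smooth affine curve of genus $g$ with $n$ punctures over $\Fb$. We determine all the profinite quotients of its \'etale fundamental group. They are the second countable groups whose maximal prime-to-$p$ quotient is generated by $2g+n-1$ elements, and whose open subgroups have finitely generated maximal prime-to-$p$ quotients. For finite groups this is Abhyankar's conjecture, proved by Raynaud and Harbater. The same conditions describe the second countable quotients over any algebraically closed field of characteristic $p$.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. There are few varieties over $k$ whose \'etale fundamental group is known. Hilbert schemes of points on a projective surface are a favourable case, because their fundamental groups are abelian. Paul and Sebastian \cite{PS}, following work of Biswas and Hogadi, computed even their fundamental group schemes in terms of those of the surface, for $p>3$. Affine varieties lie at the other extreme, and the structure of $\pi_1(\A^1_k)$ is already unknown.

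For a profinite group $G$, let $p(G)$ be the closed subgroup generated by its pro-$p$ subgroups. Let $U$ be the complement of $n\geq1$ points in a connected smooth projective curve of genus $g$ over $k$. Abhyankar \cite{Ab} conjectured that a finite group $G$ is a quotient of $\pi_1(U)$ exactly when $G/p(G)$ is generated by $2g+n-1$ elements. After Serre \cite{Se} had treated solvable groups on $\A^1$, Raynaud \cite{Ra} proved the conjecture for $\A^1$ and Harbater \cite{Ha1} proved it in general. Pop \cite{Po} extended it to finite embedding problems; see also \cite{Ha2}.

Since $\pi_1(U)$ is not finitely generated, its finite quotients do not determine its infinite ones. For example, let $M$ be a nontrivial irreducible $\mathbb F_\ell[\Z/p]$-module, with $\ell\neq p$. Every finite quotient of $M^{\mathbb N}\rtimes\Z/p$ is a quotient of $\pi_1(\A^1)$. The group itself is not, because an Artin--Schreier cover has finite genus. We prove that this is the only kind of additional obstruction.

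\begin{theorem-nonumber}[Theorem \ref{main}]
A second countable profinite group $G$ is a quotient of $\pi_1(U)$ if and only if
\begin{enumerate}[\rm(i)]
\item $G/p(G)$ is generated by $2g+n-1$ elements, and
\item $H/p(H)$ is finitely generated for every open subgroup $H\subset G$.
\end{enumerate}
\end{theorem-nonumber}

If $k$ is countable, for instance $k=\Fb$, then $\pi_1(U)$ is second countable, and the theorem lists all its quotients. Condition (ii) is automatic when $G$ is finitely generated. Thus Abhyankar's conjecture holds without change for all finitely generated profinite groups. The theorem can also be applied to other fundamental groups, with the following outcome.

\begin{theorem-nonumber}[Corollaries \ref{curves} and \ref{varieties}]
Assume that $k$ is countable.
\begin{enumerate}[\rm(a)]
\item If two smooth affine curves have the same Euler characteristic, then each of their fundamental groups is a retract of the other.
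\item The groups $\pi_1(\A^m)$ and $\pi_1(\Hilb^m(\A^2))$, for $m\geq1$, all have the same profinite quotients. In particular, $\pi_1(\A^1)$ surjects onto each of them.
\end{enumerate}
\end{theorem-nonumber}

By Tamagawa \cite{Ta}, the isomorphism class of $\pi_1(U)$ determines the pair $(g,n)$. Part (a) shows that surjections are far less rigid. The group $\pi_1(\PP^1\setminus\{0,1,\infty\})$ surjects onto the fundamental group of every once-punctured elliptic curve, although there is no dominant morphism from the first curve to the second.

The paper is arranged as follows. The known results that we use are stated in \S2. In \S3 we prove a generation theorem for profinite groups with finite Sylow $p$-subgroups. In \S4 we construct covers whose groups are generated in the way that this theorem provides. In \S5 we solve a class of infinite embedding problems and deduce the results above.

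Let us explain the idea. We write $G$ as the limit of the groups $G/p(N)$, where $N$ is open and normal. Each of these is a finite extension of a finitely generated group of order prime to $p$. A cover with such a group acquires all its wild ramification at a finite level. One choice of conductors must therefore suffice for infinitely many finite quotients, and the theorems on finite groups give no such uniformity. We show that finitely many conjugates of one element of order $p$ supply all the missing generators. We give each conjugate its own branch point, and merge these points in a smooth family of Artin--Schreier curves. Finally we patch the resulting cover into a small disc near a puncture.

Several ingredients are borrowed. The patching by Runge approximation follows \cite{Ra} and \cite{Po}, and we use Pop's theorem itself. Splitting a wild branch point without changing the genus is a familiar device in the deformation theory of Artin--Schreier covers; see, for example, \cite{Po2}. The counting of maximal subgroups in \S3 is the method of Mann \cite{Ma}. That section depends, through the cited results, on the classification of finite simple groups.

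The method has limits. It needs a puncture, so it says nothing about projective curves. In particular, we do not decide whether the fundamental group of a projective curve over $\Fb$ can have a nonabelian free profinite quotient. Nor do we treat the non-reduced quotients of Nori's fundamental group scheme.

\section{Fundamental Groups of Curves}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $U\subset X$ is the complement of $n\geq1$ points in a connected smooth projective curve of genus $g$. We put $\pi=\pi_1(U)$ and omit base points.

\subsection{Finite quotients}

Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological. A group is \emph{pro-$p'$} if its finite quotients have order prime to $p$. A group $G$ is \emph{quasi-$p$} if $G=p(G)$. For every $G$, the subgroup $p(G)$ is quasi-$p$, and $G/p(G)$ is the maximal pro-$p'$ quotient.

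\begin{theorem}\label{known}
The following statements hold.
\begin{enumerate}[\rm(a)]
\item \textup{(Grothendieck \cite[XIII, 2.12]{SGA1})} The tame quotient of $\pi$ is finitely generated, and $\pi/p(\pi)$ is a free pro-$p'$ group of rank $2g+n-1$.
\item \textup{(\cite{Se})} The group $\pi$ has cohomological dimension at most one. Hence homomorphisms from $\pi$ lift along any surjection of profinite groups.
\item \textup{(Pop \cite{Po}; see also \cite{Ha2})} Let $E\to B$ be a surjection of finite groups with quasi-$p$ kernel. Then every surjection $\pi\to B$ lifts to a surjection $\pi\to E$.
\end{enumerate}
\end{theorem}

\subsection{Specialization}

Let a finite group $\Gamma$ act on a connected scheme $V$. The equivariant fundamental group $\pi_1(V,\Gamma)$ is an extension of $\Gamma$ by $\pi_1(V)$. It equals $\pi_1(V/\Gamma)$ when the action is free. Put
\[
\Pi(V,\Gamma)=\pi_1(V,\Gamma)/p(\pi_1(V)).
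\]

\begin{lemma}\label{specialization}
Let $R$ be the strict henselization of a normal $k$-variety at a closed point. Let $V$ be the complement of finitely many disjoint sections (possibly none) in a smooth projective $R$-curve with geometrically connected fibres. Suppose that $\Gamma$ acts on $V$ over $R$. Then
\[
\Pi(V_s,\Gamma)\longrightarrow\Pi(V,\Gamma)
\]
is an isomorphism for every geometric point $s$ of $\Spec R$.
\end{lemma}

\begin{proof}
For trivial $\Gamma$ this is Grothendieck's specialization theorem \cite[XIII, 2.9--2.10]{SGA1}. In general both groups are extensions of $\Gamma$, and the map is an isomorphism on the kernels.
\end{proof}

\subsection{Rigid patching}

Let $F$ be the completion of an algebraic closure of $k((s))$. Radii of discs will lie in $|F^\times|$. For a function $f$, let $\AS(f)$ be the $\Z/p$-torsor $y^p-y=f$.

If $G$ is profinite, a $G$-cover or $G$-torsor means a compatible system indexed by the finite quotients of $G$. It is connected if each member is connected. Constructions and arguments with such systems are made at each finite level.

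We use the following standard facts; see \cite[Chapters 2--4]{FP} and \cite{Ra}.

\begin{enumerate}[(R1)]
\item Finite covers with group action, given on a finite affinoid covering of a projective $F$-curve and identified compatibly on the overlaps, glue to a finite algebraic cover.
\item If $|f|<1$ on an affinoid, then $\AS(f)$ is trivial there.
\item Polynomials are dense in the ring of functions on a finite union of disjoint closed discs in $\A^1_F$.
\item Let $\Spec A$ be a smooth affine $k$-curve. A connected finite \'etale cover of $\Spec A$ stays connected over the affinoid with ring $A\widehat\otimes_kF$, since its reduction is connected.
\end{enumerate}

We also use that each connected component of a finite flat cover of a connected affinoid maps onto that affinoid.

\section{Generation by Conjugate Elements}

\subsection{Groups of order prime to $p$}

We write $x^u=u^{-1}xu$ and $[u,x]=u^{-1}u^x$.

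\begin{lemma}\label{simple}
There are constants $m\geq1$ and $0<a\leq1$, depending only on $p$, with the following property. Let $S$ be a nonabelian finite simple group of order prime to $p$, and let $1\neq y\in S$. Then:
\begin{enumerate}[\rm(a)]
\item $S$ is generated by $m$ conjugates of $y$;
\item in a nontrivial transitive action of $S$, the proportion of points fixed by $y$ is at most $|S|^{-a}$;
\item every proper subgroup of $S$ has index at least $|S|^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Finitely many groups can be accommodated by changing $m$ and $a$. By the classification we may therefore assume that $S$ is of Lie type over $\mathbb F_q$. Since $p$ divides $q(q^{p-1}-1)$, the order formulas bound the rank of $S$ in terms of $p$.

By Guralnick and Saxl \cite{GS}, the number of conjugates of $y$ needed to generate $S$ is bounded in terms of the rank. This gives (a). By Liebeck and Saxl \cite{LS}, the proportion of points fixed by $y$ in a nontrivial primitive action is $O(q^{-1/2})$, with an absolute constant. The same bound follows for nontrivial transitive actions. As $|S|$ is at most a bounded power of $q$, we get (b). For (c), apply (b) to a nonidentity element of the subgroup, if there is one.
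\end{proof}

In the next two lemmas, $\Gamma=Q\langle x\rangle$ is a finite group, $Q$ is a normal subgroup of order prime to $p$, and $x^p=1$. We use the basic facts on coprime action and on the generalized Fitting subgroup from \cite[Chapters 3, 4 and 9]{Is}.

\begin{lemma}\label{half}
Let $\Gamma$ act transitively on a finite set $\Lambda$. Then either $x$ fixes at most half of the points, or $x$ acts trivially and $C_Q(x)$ is transitive.
\end{lemma}

\begin{proof}
We may assume that $x$ fixes a point $\lambda$. Then $Q$ is transitive, and by Glauberman's lemma $\Fix(x)$ is one orbit of $C_Q(x)$. It suffices to show that $|\Fix(x)|$ divides $|\Lambda|$.

For a prime $\ell$, choose $x$-stable Sylow $\ell$-subgroups $P_0\subset P$ of $Q_\lambda\subset Q$. The centralizers of $x$ in these are Sylow subgroups of $C_{Q_\lambda}(x)$ and $C_Q(x)$. So the $\ell$-part of $|\Fix(x)|$ is $|C_P(x):C_{P_0}(x)|$. This is at most $|P:P_0|$, which is the $\ell$-part of $|\Lambda|$.
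\end{proof}

For solvable $Q$, a bound of the following kind is due to Hartley and Isaacs \cite{HI}.

\begin{lemma}\label{linear}
Let $V$ be an irreducible representation of $\Gamma$ over a finite field of characteristic different from $p$. If $x$ acts nontrivially, then
\[
\codim V^x\geq\frac{\dim V}{4m}.
\]
\end{lemma}

\begin{proof}
Over the algebraic closure, $V$ is a sum of Galois conjugate irreducible representations. So we may work over the algebraic closure. We may also assume that $V$ is faithful. We use induction on $\dim V$.

Suppose that $V=\bigoplus_{\lambda\in\Lambda}V_\lambda$ is a nontrivial system of imprimitivity. If $x$ moves at least half of the summands, then $\codim V^x\geq\dim V/4$. Otherwise, by Lemma \ref{half}, $x$ preserves each summand and $C_Q(x)$ permutes the summands transitively. The claim then follows by induction, applied to $V_\lambda$ and its stabilizer $Q_\lambda\langle x\rangle$.

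Now let $V$ be primitive. Normal subgroups of $\Gamma$ then act isotypically, and abelian normal subgroups act by scalars. If $x$ centralizes $Q$, it is a scalar and $V^x=0$. Assume that it does not. Then $x$ does not centralize the generalized Fitting subgroup $F^*(Q)$. Indeed, otherwise $[Q,x]\subset C_Q(F^*(Q))\subset F^*(Q)$, and $[Q,x]=[Q,x,x]=1$. There are two cases.

First suppose that $y=[u,x]\neq1$ for some $u$ in the Fitting subgroup $N$ of $Q$. All characteristic abelian subgroups of $N$ are scalar, so $N$ has class at most two and scalar centre. Hence $y$ is either scalar, or conjugate to $\zeta y$ for a scalar $\zeta\neq1$. In both cases $\codim V^y\geq\dim V/2$. Since $y$ is a product of two conjugates of $x^{\pm1}$, we get $\codim V^x\geq\dim V/4$.

Next suppose that $x$ does not centralize some component $L$ of $Q$. The product of all components acts isotypically and has $L$ as a normal subgroup, so $V^L=0$. There is a noncentral element $y\in L$ which is a product of at most four conjugates of $x^{\pm1}$. If $L^x=L$, then $x$ acts nontrivially on $L/Z(L)$, and we take a suitable $[u,x]$ with $u\in L$. If $L^x\neq L$, these two subgroups commute, and we take $[[u,x],v]=[u^{-1},v]$ for suitable $u,v\in L$.

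By Lemma \ref{simple}(a), some $m$ conjugates of $y$ generate $L$ modulo its centre. They generate $L$, because $L$ is perfect. So there are at most $4m$ conjugates of $x$ with no common nonzero fixed vector. The inequality follows.
\end{proof}

\subsection{Fixed points in primitive actions}

\begin{proposition}\label{fixed}
For each $e\geq1$ there is $c=c(p,e)>0$ with the following property. Let $E$ be a finite primitive permutation group on a set $\Omega$ of size $d$. Suppose that $E$ has a transitive normal subgroup $Q$ of order prime to $p$ and index at most $e$. Then every $x\in E$ of order $p$ fixes at most $d^{1-c}$ points.
\end{proposition}

\begin{proof}
We may assume that $x$ fixes a point $\omega$. Choose a minimal normal subgroup $M$ of $E$ inside $Q$. It is transitive, so $x$ does not centralize it.

Suppose that $M$ is abelian. Then $|M|=d$ and $|\Fix(x)|=|M^x|$. By Clifford's theorem, $M$ is a sum of at most $e$ irreducible $Q$-modules of equal dimension. So each of its composition factors under $Q\langle x\rangle$ has dimension at least $(\dim M)/e$. The action of $x$ is semisimple, and hence is nontrivial on some factor. Lemma \ref{linear} gives $|M^x|\leq d^{1-1/(4me)}$.

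Now let $M=S_1\times\cdots\times S_t$, where the $S_i$ are copies of a nonabelian simple group $S$. For $A\subset\{1,\ldots,t\}$ put $M_A=\prod_{i\in A}S_i$, and let $d(A)$ be the common size of the orbits of $M_A$. Let $A^+$ be the set of indices $i$ such that $x$ does not centralize $S_i$.

\emph{Step 1. We have $d(A^+)\geq d^{1/(2e)}$.} Take an orbit of $Q\langle x\rangle$ on the factors which meets $A^+$. It has at least $t/e$ elements. By Lemma \ref{half}, either $x$ moves at least half of them, or $C_Q(x)$ is transitive on them and they all lie in $A^+$. Thus $|A^+|\geq t/(2e)$.

The ratio
\[
d(A\cup\{i\})/d(A)=|S_i:S_i\cap M_AM_\omega|
\]
does not increase when $A$ is enlarged. Let $\nu_i$ be its value for $A=\{1,\ldots,i-1\}$. Then $\prod_i\nu_i=d$, and $d(A)\geq\prod_{i\in A}\nu_i$ for every $A$. The function $d(A)$ is invariant under $E$, and $E$ is transitive on the factors. Taking the geometric mean over the translates of $A$ gives $d(A)\geq d^{|A|/t}$. This proves Step 1.

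\emph{Step 2.} Let $N$ be the product of the factors in one $\langle x\rangle$-orbit in $A^+$, so that $N\cong S$ or $N\cong S^p$. Let $N\langle x\rangle$ act on a set $\Delta$, with $N$ transitive. We claim that $x$ fixes at most $|\Delta|^{1-a/(3p)}$ points of $\Delta$.

We may assume $|\Delta|>1$. Then $N$ acts faithfully, since it is a minimal normal subgroup of $N\langle x\rangle$. Let $y\in N$ have a nontrivial coordinate $y_i\in S_i$. Consider an orbit of $S_i$, with point stabilizer $T\neq S_i$. If $T\neq1$, the stabilizer in $S_i$ of a fixed point of $y$ is normalized by $y_i$, and we apply Lemma \ref{simple}(b) to the conjugacy class of $T$. If $T=1$, two fixed points of $y$ in the orbit differ by an element of $C_{S_i}(y_i)$, and we apply Lemma \ref{simple}(c). In either case $y$ fixes a proportion at most $|S|^{-a}$ of the orbit. The same bound therefore holds on $\Delta$.

Let $\delta$ be the proportion of $\Delta$ fixed by $x$. For uniformly random $u\in N$, the expected proportion fixed by both $x$ and $x^u$ is $\delta^2$. These points are fixed by $x^{-1}x^u\in N$. This element is trivial with probability $|N:C_N(x)|^{-1}$, which is at most $|S|^{-a}$ by Lemma \ref{simple}(c). Hence $\delta^2\leq2|S|^{-a}$. Lemma \ref{half} gives $\delta\leq1/2$, so
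\[
\delta^3\leq|S|^{-a}\leq|\Delta|^{-a/p}.
\]
This proves the claim.

\emph{Step 3.} Let $N_1,\ldots,N_h$ be all the groups considered in Step 2. Let $\Omega_j$ be the set of orbits of $N_1\cdots N_j$ on $\Omega$, with $\Omega_0=\Omega$. The maps $\Omega_{j-1}\to\Omega_j$ commute with $x$. Their fibres are $N_j$-orbits of a common size $d_j$, and $\prod_jd_j=d(A^+)$. Applying Step 2 to the fibres over fixed points, we obtain
\[
|\Fix(x)|\leq|\Omega_h|\prod_jd_j^{\,1-a/(3p)}
=d\cdot d(A^+)^{-a/(3p)}\leq d^{\,1-a/(6pe)}.\qedhere
\]
\end{proof}

\subsection{A generation theorem}

\begin{proposition}\label{generation}
Let $E$ be a finitely generated profinite group with an open normal pro-$p'$ subgroup $Q$. Let $x\in E$ have order $p$, and let $K$ be its normal closure. Let $E_1\subset E$ be a subgroup such that $E_1Q=E_1K=E$. Then there are $r\geq1$ and $u_1,\ldots,u_r\in Q$ with
\[
E=\langle E_1,x^{u_1},\ldots,x^{u_r}\rangle.
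\]
\end{proposition}

\begin{proof}
Borovik, Pyber and Shalev \cite{BPS} prove the following. If a profinite group is finitely generated, and some finite group is not a quotient of any of its open subgroups, then there is $b$ such that it has at most $d^b$ maximal open subgroups of index $d$, for all $d$. This applies to $E$, whose Sylow $p$-subgroups are finite.

Let $H\supset E_1$ be a maximal open subgroup of index $d$. The group $Q$ is transitive on $E/H$. The element $x$ acts nontrivially on $E/H$, since otherwise $H\supset E_1K=E$. By Proposition \ref{fixed}, a Haar random element $u\in Q$ satisfies $x^u\in H$ with probability at most $d^{-c}$, where $c=c(p,|E:Q|)$.

Choose $u_1,\ldots,u_r$ independently. Every proper subgroup lies in a maximal open subgroup. So the probability that $E_1$ and the $x^{u_j}$ fail to generate $E$ is at most $\sum_{d\geq2}d^{\,b-cr}$. This is less than $1$ for large $r$.
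\end{proof}

\section{Construction of Covers}

\subsection{Merging branch points}

\begin{proposition}\label{merge}
Let $Q\rtimes\langle x\rangle$ be a profinite group, where $Q$ is pro-$p'$ and $x$ has order $p$. Let $u_1,\ldots,u_r\in Q$, with $r\geq1$, and put
\[
K_0=\langle x,x^{u_1},\ldots,x^{u_r}\rangle.
\]
Then there is a connected $K_0$-torsor on $\Spec k[w]$ whose restriction to $k((1/w))$ is induced from $\AS(w^{pr+1})$ by the map $\Z/p\to K_0$, $1\mapsto x$.
\end{proposition}

\begin{proof}
Put $x_0=x$ and $x_j=x^{u_j}$. There is a homomorphism $\epsilon:K_0\to\Z/p$ with pro-$p'$ kernel which sends every $x_j$ to $1$.

Let $(z:z_0)$ be coordinates on $\PP^1$. For $\lambda\in\A^r$ put $\gamma=\prod_{j=1}^r(z-\lambda_jz_0)$. Consider the curve $Y_\lambda$ defined by
\begin{equation}\label{family}
z\,(Y^p-\gamma^{p-1}YT^{p-1})=z_0^{pr+1}T^p
\end{equation}
in the projective completion of the line bundle $\mc O_{\PP^1}(r)$, whose fibre coordinate is $Y/T$. This family is finite and flat over $\PP^1\times\A^r$, and $\Z/p$ acts on it by $Y\mapsto Y+\gamma T$. Setting $z_0=1$ and $y=Y/(\gamma T)$, we see that away from $z\gamma=0$ it is the torsor
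\[
\AS\bigl(1/(z\gamma^p)\bigr).
\]

The curve $Y_0$ is \'etale over $z\neq0$. Its unique point over $z=0$ is smooth, since the equation there is $z(1-\gamma^{p-1}T^{p-1})=T^p$. So $Y_0$ is the smooth projective model of $\AS(w^{pr+1})$, with $w=1/z$. The family is therefore smooth, with geometrically connected fibres, over a neighbourhood of $0\in\A^r$.

Choose distinct $c_1,\ldots,c_r\in k^\times$ and $\mu\in F$ with $|\mu|>1$. Put $\lambda_j=\mu c_j$ and $\lambda_0=0$. The point $\lambda=(\lambda_1,\ldots,\lambda_r)$ lies over the generic point of a line through $0\in\A^r_k$. Thus $Y_\lambda$ is smooth, and Lemma \ref{specialization} gives an isomorphism
\begin{equation}\label{same}
\Pi(Y_\lambda,\Z/p)\cong\Pi(Y_0,\Z/p)
\end{equation}
compatible with the projections to $\Z/p$.

Let $D_j=\{|z-\lambda_j|\leq1\}$ for $0\leq j\leq r$. Let $W$ be the complement in $\PP^1_F$ of the corresponding open discs. On $W$ we have $|1/(z\gamma^p)|<1$, so $Y_\lambda$ has a section over $W$ by (R2). By \eqref{family}, $Y_\lambda$ has a single point over each $\lambda_j$. Hence $Y_\lambda|_{D_j}$ is connected.

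Take the trivial $K_0$-torsor over $W$. Over $D_j$, take the cover induced from $Y_\lambda|_{D_j}$ by $1\mapsto x_j$. The section identifies these covers on the overlaps, and (R1) gives a $K_0$-cover $Z$ of $\PP^1_F$. By construction, $Z$ is a torsor over $Y_\lambda$ under $\ker\epsilon$. The component of $Z$ containing the unit section over $W$ contains each $Y_\lambda|_{D_j}$, and so is stable under each $x_j$. Therefore $Z$ is connected.

By \eqref{same}, there is a connected $K_0$-cover of $\PP^1_k$ which is a torsor over $Y_0$ under $\ker\epsilon$. It is \'etale over $\Spec k[w]$. Its inertia groups over $w=\infty$ map isomorphically to $\Z/p$, so they are the Sylow $p$-subgroups of $K_0$. One of them is $\langle x\rangle$, which gives the assertion about $k((1/w))$.
\end{proof}

\subsection{Patching near a puncture}

Fix a point $\infty\in X\setminus U$ with local parameter $z$, and an inertia subgroup of $\pi$ at this point.

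\begin{proposition}\label{patch}
Let $E$ be a profinite group with an open normal pro-$p'$ subgroup $Q$, and let $\beta_1:\pi\to E$ be a homomorphism with image $E_1$. Let $I$ and $P$ be the images of the inertia and wild inertia groups at $\infty$. Let $C\subset Z(P)$ be an elementary abelian subgroup which is normal in $I$, and let $K$ be a normal subgroup of $E$ containing $C$. Suppose that
\[
E=\langle E_1,x^{u_1},\ldots,x^{u_r}\rangle
\]
for some $1\neq x\in C$ and $u_1,\ldots,u_r\in Q$, with $r\geq1$. Then there is a surjection $\pi\to E$ which agrees with $\beta_1$ modulo $K$.
\end{proposition}

\begin{proof}
Put $K_0=\langle x,x^{u_1},\ldots,x^{u_r}\rangle\subset K$. Let $\mc Z$ be the $K_0$-torsor on the $w$-line given by Proposition \ref{merge}.

\emph{Step 1: the discs.} The parameter $z$ identifies the residue disc of $\infty$ in $X_F$ with $\{|z|<1\}$. Fix $\rho<1$ and let $\Delta=\{|z|\leq\rho\}$. Over $k((z))$, the torsor defined by $\beta_1$ is induced from an $I$-torsor. Let $\mc T$ be the pullback of this $I$-torsor to $\mc O(\Delta)[1/z]$.

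Choose $z_1\in F$ with $0<|z_1|<\rho$. For small $\varepsilon<|z_1|$, the torsor $\mc T$ is trivial on
\[
D=\{|z-z_1|\leq\varepsilon\}.
\]
Indeed, $I$ embeds in $I/(I\cap Q)\times I/P$. The torsor under the first factor is finite, so it splits near $z_1$. The torsor under the second factor is given by roots of $z$ of order prime to $p$, and all of these exist on $D$.

Fix a trivialization of $\mc T|_D$. Choose $b\in F$ with $|b|\varepsilon>1$, and use $w=b(z-z_1)$ as coordinate on $D$. Then $D$ contains the disc $|w|\leq1$, and $|w|>1$ on the circle $\partial D=\{|z-z_1|=\varepsilon\}$.

\emph{Step 2: a twist of $\mc T$.} Let $\mc C=\mc T\times^IC$, where $I$ acts on $C$ by conjugation. This is a sheaf of automorphisms of $\mc T$, and our trivialization identifies it with $C$ over $D$. Since $P$ centralizes $C$, the sheaf $\mc C$ comes from a local system on the punctured $z$-line. This local system becomes constant on a Kummer cover $v^{-l}=z$, with $p\nmid l$.

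In the $v$-line, the preimage of $D$ consists of $l$ disjoint closed discs $D_1,\ldots,D_l$, each mapping isomorphically to $D$. They are disjoint from the disc $D_0=\{|v|\leq\rho^{-1/l}\}$, which contains the preimage of $\partial\Delta=\{|z|=\rho\}$. By (R3) there is $f\in F[v]$ such that
\[
|f-w^{pr+1}|<1\ \text{ on }D_1,\qquad |f|<1\ \text{ on }D_i\ \text{ for }i\neq1.
\]

Identify the pullback of $\mc C$ with $C$, in the way that agrees on $D_1$ with the identification already chosen. Push $\AS(f)$ forward by $1\mapsto x$, and let $\xi$ be the corestriction of this torsor along the Kummer cover. It is a $\mc C$-torsor on the punctured $z$-line. By (R2), $\xi$ is trivial over $\partial\Delta$, and over $D$ it is induced from $\AS(w^{pr+1})$ by $1\mapsto x$.

Let $\mc T'$ be the twist of $\mc T$ by $\xi$. This is an $I$-torsor over $\mc O(\Delta)[1/z]$ with three properties:
\begin{enumerate}[(1)]
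\item $\mc T'/C=\mc T/C$;
\item $\mc T'\cong\mc T$ over $\partial\Delta$, compatibly with (1);
\item over $D$, the torsor $\mc T'$ is induced from $\AS(w^{pr+1})$ by $1\mapsto x$, compatibly with (1) and the trivialization of $\mc T/C$.
\end{enumerate}

\emph{Step 3: gluing.} Cover $X_F$ by the three connected affinoids
\[
X_0=X_F\setminus\{|z|<\rho\},\qquad W=\Delta\setminus\{|z-z_1|<\varepsilon\},\qquad D.
\]
On them take, respectively, the $E_1$-cover defined by $\beta_1$, the $I$-cover $\mc T'$, and the $K_0$-cover $\mc Z$. The first two are extended across the punctures by normalization. Induce all three to $E$.

Property (2) identifies the first two induced covers over $\partial\Delta$. Elements of $k((1/w))$ converge on $\partial D$. So property (3) and Proposition \ref{merge} identify the last two over $\partial D$, both being induced from $\AS(w^{pr+1})$. By (R1) we get an $E$-cover of $X_F$ which is a torsor over $U_F$. The compatibilities in (1)--(3), together with $C,K_0\subset K$, show that its quotient by $K$ is the cover defined by $\beta_1$ modulo $K$.

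This $E$-cover is connected. By (R4), the $E_1$-cover of $X_0$ and the $K_0$-cover of $D$ are connected. Consider the component of the glued cover which contains the former. Every component of $\mc T'|_W$ has points over $\partial\Delta$, so our component contains all of $\mc T'|_W$. It therefore meets $\mc Z$ over $\partial D$, and so contains $\mc Z|_D$. Thus it is stable under $\langle E_1,K_0\rangle=E$.

We have obtained a surjection $\psi:\pi_1(U_F)\to E$. After conjugation, it agrees modulo $K$ with the composite of $\pi_1(U_F)\to\pi$ and $\beta_1$.

\emph{Step 4: descent to $k$.} Let $\Gamma=E/Q$, and let $V_F\to U_F$ be the finite $\Gamma$-torsor defined by $\psi$. Then $\psi$ factors through $\Pi(V_F,\Gamma)$.

The torsor $V_F$, its smooth compactification and its punctures are defined over a normal finitely generated $k$-subalgebra $A\subset F$. After localizing $A$, the compactification is smooth over $A$ with geometrically connected fibres, and the punctures are disjoint sections. Let $R$ be the strict henselization of $A$ at a closed point. It is a domain algebraic over $A$, so we may embed it in $F$ over $A$.

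By Lemma \ref{specialization}, $\psi$ extends to $\psi_R:\pi_1(U_R)\to E$, and the restriction of $\psi_R$ to the closed fibre $U$ is surjective. Moreover, $\pi_1(U_F)\to\pi_1(U_R)$ is surjective. To see this, note that a connected finite \'etale cover of $U_R$ is normal and has an $R$-point, so its generic fibre is geometrically connected. Hence $\psi_R$ agrees modulo $K$ with the composite of $\pi_1(U_R)\to\pi$ and $\beta_1$. Its restriction to the closed fibre is, up to conjugation, the required surjection.
\end{proof}

\section{Quotients of the Fundamental Group}

\subsection{Infinite embedding problems}

\begin{theorem}\label{embedding}
Let $E$ be a finitely generated profinite group with an open pro-$p'$ subgroup. Let $K\subset E$ be a normal quasi-$p$ subgroup. Then every surjection $\beta:\pi\to E/K$ lifts to a surjection $\pi\to E$.
\end{theorem}

\begin{proof}
We use induction on the order of a Sylow $p$-subgroup of $K$, which is finite. If this order is $1$, then $K=1$ and there is nothing to prove.

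Otherwise, among the nontrivial quasi-$p$ subgroups of $K$ which are normal in $E$, choose one, $K'$, whose Sylow $p$-subgroups have the least order. By induction, $\beta$ lifts to a surjection onto $E/K'$. So we may assume $K=K'$. The normal closure in $E$ of any element of order $p$ in $K$ now contains a Sylow $p$-subgroup of $K$. It then contains all of them, and so equals $K$.

Fix an open normal pro-$p'$ subgroup $Q\subset E$. Put
\[
\bar E=E/Q,\qquad \bar K=KQ/Q,\qquad \bar B=E/KQ.
\]
The group $\bar K$ is finite, nontrivial and quasi-$p$. Let $V\to U$ be the $\bar B$-cover defined by $\beta$. Apply Theorem \ref{known}(c) to the $N$-fold fibre power of $\bar E$ over $\bar B$. This gives a connected cover of $V$ with group $\bar K^N$. The number of generators of $\bar K^N$ tends to infinity with $N$. So for large $N$ this cover is wildly ramified, by Theorem \ref{known}(a) for $V$.

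Projecting to a suitable factor, we get a surjection $\bar\beta_1:\pi\to\bar E$ which agrees with $\beta$ in $\bar B$, and a puncture $\infty$ at which the image of wild inertia meets $\bar K$ nontrivially. The pair $(\bar\beta_1,\beta)$ maps $\pi$ to
\[
\bar E\times_{\bar B}E/K=E/(Q\cap K).
\]
By Theorem \ref{known}(b), it lifts to $\beta_1:\pi\to E$. The image $E_1$ of $\beta_1$ satisfies $E_1Q=E_1K=E$.

Let $P\subset I$ be the images under $\beta_1$ of wild inertia and inertia at $\infty$. We have $P\cap KQ\neq1$. Since $KQ/K$ is pro-$p'$, it follows that $P\cap K\neq1$, and hence that $Z(P)\cap K\neq1$. Let $C$ consist of the elements of order dividing $p$ in $Z(P)\cap K$. This subgroup is normal in $I$.

Choose $1\neq x\in C$. Its normal closure in $E$ is $K$. By Proposition \ref{generation}, there are $u_1,\ldots,u_r\in Q$ with $E=\langle E_1,x^{u_1},\ldots,x^{u_r}\rangle$. Proposition \ref{patch} now gives the required surjection.
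\end{proof}

\subsection{The classification}

\begin{theorem}\label{main}
A second countable profinite group $G$ is a quotient of $\pi_1(U)$ if and only if
\begin{enumerate}[\rm(i)]
\item $G/p(G)$ is generated by $2g+n-1$ elements, and
\item $H/p(H)$ is finitely generated for every open subgroup $H\subset G$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are necessary by Theorem \ref{known}(a), applied to $U$ and to its connected finite \'etale covers.

Conversely, assume (i) and (ii). Choose open normal subgroups $G=N_0\supset N_1\supset\cdots$ with trivial intersection, and put $G_i=G/p(N_i)$. Then $G=\varprojlim G_i$. The open subgroup $N_i/p(N_i)$ of $G_i$ is pro-$p'$, and is finitely generated by (ii). Hence $G_i$ is finitely generated. The kernel of $G_{i+1}\to G_i$ is $p(N_i)/p(N_{i+1})$, which is quasi-$p$.

By (i) and Theorem \ref{known}(a), there is a surjection $\pi\to G_0$. By Theorem \ref{embedding}, it lifts successively to surjections $\pi\to G_i$. Their limit is a surjection $\pi\to G$.
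\end{proof}

\begin{corollary}\label{fg}
A finitely generated profinite group $G$ is a quotient of $\pi_1(U)$ if and only if $G/p(G)$ is generated by $2g+n-1$ elements. In particular, some open subgroup of $\pi_1(U)$ surjects onto a nonabelian free profinite group.
\end{corollary}

\begin{proof}
Open subgroups of $G$ are finitely generated, so (ii) holds. For the last assertion, take the profinite completion of $\Z/p*\Z/p*\Z/p$. It is quasi-$p$ and has an open nonabelian free subgroup.
\end{proof}

\subsection{Comparison with other varieties}

In this subsection $k$ is countable. The fundamental group of any connected $k$-scheme of finite type is then second countable.

\begin{corollary}\label{curves}
Let $U'$ be a connected smooth affine curve of genus $g'$ with $n'$ punctures. There is a surjection $\pi_1(U)\to\pi_1(U')$ if and only if $2g+n\geq2g'+n'$. In that case $\pi_1(U')$ is a retract of $\pi_1(U)$.
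\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $G=\pi_1(U')$, using Theorem \ref{known}(a). The surjection splits by Theorem \ref{known}(b) for $U'$.
\end{proof}

\begin{corollary}\label{varieties}
Let $Z$ be a connected smooth quasi-projective $k$-variety. Then $\pi_1(Z)$ is a quotient of $\pi_1(U)$ if and only if its maximal pro-$p'$ quotient is generated by $2g+n-1$ elements. Moreover, for every $m\geq1$, the groups $\pi_1(\A^m)$ and $\pi_1(\Hilb^m(\A^2))$ have the same profinite quotients as $\pi_1(\A^1)$.
\end{corollary}

\begin{proof}
The maximal pro-$p'$ quotient of the fundamental group of a connected smooth quasi-projective variety is finitely generated \cite{Or}. Applied to the covers of $Z$, this gives condition (ii). The first assertion follows from Theorem \ref{main}.

Affine spaces have no nontrivial connected Galois covers of degree prime to $p$, by the case of $\A^1$ and the prime-to-$p$ K\"unneth formula \cite{Or}. The scheme $\Hilb^m(\A^2)$ is smooth and irreducible \cite{Fo}. Let $x,y$ be the coordinates on $\A^2$. The subschemes whose coordinate ring has basis $1,x,\ldots,x^{m-1}$ form an open subset isomorphic to $\A^{2m}$. Hence $\pi_1(\Hilb^m(\A^2))$ is a quotient of $\pi_1(\A^{2m})$. Both groups in the statement are thus quasi-$p$, and so are quotients of $\pi_1(\A^1)$.

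In the other direction, the characteristic polynomial of multiplication by $x$ retracts $\Hilb^m(\A^2)$ onto $\Hilb^m(\A^1)=\A^m$, which retracts onto $\A^1$. So both groups surject onto $\pi_1(\A^1)$.
\end{proof}

\end{document}
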